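# The lifetime of a flux loop at zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero temperature plaquette dynamics on $\mathbb Z^d$, $d\ge2$. It governs the flux loops of the $\mathbb Z_2$ lattice gauge theory, and it is the asynchronous form of the local decoder of Dennis, Kitaev, Landahl and Preskill for the 4D toric code. We prove the Lifshitz law, without logarithmic corrections: any family of loops in a box of side $L$ disappears within a time of order $L^2$, and this order is sharp. We deduce that the decoder corrects independent errors of small density. The proof rests on a signed count of corners and uses no monotone coupling.

## Introduction

According to the Lifshitz law [15], a defect of diameter $L$ driven by its own tension should disappear in a time of order $L^2$. For the contour of a planar Ising droplet at zero temperature, this is a theorem. It was proved in [8] for a simplified dynamics and in [10, 6] for the Glauber dynamics, whose scaling limit was then found in [14]. For Ising droplets in higher dimensions, the upper bound was obtained up to logarithms in [6, 13]. The proofs for the Glauber dynamics compare droplets by inclusion. A loop of $\mathbb Z^d$ has no inside when $d\geq3$, so this comparison is lost. Moreover, two strands can meet and reconnect without any change of length.

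We deal here with such loops. They are the excitations of Wegner's gauge theory [21] and of the toric code in dimensions three and four. Dennis, Kitaev, Landahl and Preskill [9] proposed to correct the errors of the 4D code with the simplest symmetric rule: flip a plaquette if this shortens the loops, and toss a coin in case of a tie. Three lines of work are close to ours.

- This rule and a parallel version of it have been simulated in [5, 18].
- Thresholds have been proved for rules of Toom's type, which sweep the loops in a preferred direction [12, 17]. The symmetric rule has no such direction and must rely on curvature alone.
- At low positive temperature, mixing between logical sectors is slow [16, 20]. Bergamaschi, Gheissari and Liu [2] prove rapid mixing within a sector for updates of polylogarithmic size. They leave single updates open and identify the lack of monotonicity as the obstacle.

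For the symmetric rule in dimension $d\ge3$, we have found in the literature neither a polynomial bound on the lifetime of a loop nor a proof of a threshold.

Our results concern two kinds of initial conditions. We denote by $\tau$ the time at which the last loop disappears.

**Deterministic initial condition.** For any family of loops in $[-L,L]^d$, however dense or tangled,
$$\mathbb P(\tau>KL^2)\le \exp(-L^{1-\varepsilon}),$$
where $K$ does not depend on $L$. Conversely, a loop of length $O(L)$ whose projection surrounds a square of side proportional to $L$ survives for a time $cL^2$.

**Random initial condition.** If the plaquettes carry independent errors of small density, the dynamics fixates on $\mathbb Z^d$, with tail $\exp(-t^{1/2-\varepsilon})$. On a torus of side $N$, it corrects the errors in a time $(\log N)^{2+\varepsilon}$ with high probability.

The main idea comes from Cerf and Louhichi [7]. They write the local drift of a planar droplet as a signed count of corners, observe that this count telescopes along the contour, and average over windows to recover the slope. The count makes sense for a curve which bounds nothing. Let $(x_i)$ be the vertices of a loop, $a_i=x_i-x_{i-1}$ its steps, and $\varphi$ a smooth weight. A corner flip moves $x_i$ to $x_i+a_{i+1}-a_i$. The first order terms telescope, so that
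$$\sum_i\big(\varphi(x_i+a_{i+1}-a_i)-\varphi(x_i)\big)\approx-\sum_iD^2\varphi(x_i)(a_i,a_{i+1}).$$

Two difficulties remain. As in [7], the right side depends on the microscopic proportion of corners. In addition, each contact between two strands produces a first order error, larger by a factor $L$ than the terms we keep. We remove both at once, by proving that the steps along almost every short path are well shuffled. A contact is incompatible with this property: among three arms leaving a vertex, one cannot be the prolongation of both the others.

Several other tools are borrowed. Our convex weight imitates the sphere barriers of Brakke [3]. The passage from a Dirichlet form inequality to an exponential estimate follows Kipnis, Olla and Varadhan [11], and a conjugation of the generator similar to ours appears in [6]. The merging of boxes goes back to [1], and the renormalization is modelled on [10, 4].

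We treat only zero temperature and asynchronous updates, with exact measurements and no new errors during the decoding. We do not derive the scaling limit of the loop.

## 1 The model

We fix $d\ge2$ and $0<\alpha\le1$. A *plaquette* is a unit square of $\mathbb Z^d$. A *cycle* is a set $\gamma$ of edges in which every vertex has even degree, and $|\gamma|$ is its number of edges. For a plaquette $P$, let $\nu(\gamma,P)$ be the number of edges of $P$ which belong to $\gamma$. Let $\gamma^P$ be the cycle obtained by replacing them with the other edges of $P$. The process $(\gamma_t)_{t\ge0}$ has generator
$$\mathcal Lf(\gamma)=\sum_Pc(\gamma,P)\big(f(\gamma^P)-f(\gamma)\big),\qquad
c(\gamma,P)=\begin{cases}1&\text{if }\nu(\gamma,P)\ge3,\\ \alpha&\text{if }\nu(\gamma,P)=2,\\0&\text{otherwise.}\end{cases}$$
To construct it, we give each plaquette a Poisson clock of rate one, whose rings carry independent uniform marks in $[0,1]$. The plaquette flips when the mark is less than $c(\gamma,P)$. We set $\tau=\inf\{t:\gamma_t=\emptyset\}$.

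A flip with $\nu=2$ is called *neutral*. It preserves $|\gamma|$, and the reverse flip has the same rate. Every other flip lowers $|\gamma|$ by at least $2$. We denote by $\mathcal L_0$ the part of $\mathcal L$ corresponding to the neutral flips.

For a set $\xi$ of plaquettes, $\partial\xi$ is the cycle formed by the edges lying in an odd number of them. If $\gamma_0=\partial\xi_0$ and each flip changes the membership of the plaquette in $\xi$, then $\gamma_t=\partial\xi_t$ at all times. In coding terms, $\xi_t$ is the error and $\gamma_t$ is the syndrome. The same definitions apply on the torus $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$. The errors are *corrected* if $\tau<\infty$ and $\xi_\tau$ is the boundary modulo $2$ of a set of three-dimensional cells.

For $d=2$ we get the contours of the Ising model, and for $d=3$ the flux loops of the gauge theory. For $d=4$ and $\alpha=1/2$ we get the rule of [9], applied to either of the two types of errors.

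## 2 Notation

The constants $c,C$ depend only on $d$ and $\alpha$ unless stated otherwise. Distances and diameters refer to the supremum norm, while $|\cdot|$ and $|\cdot|_1$ are the Euclidean and $\ell^1$ norms. A *box* is a product of integer intervals. We write $B(x,r)$ for the ball of radius $r$ around $x$, and $\Lambda_L=B(0,L)$.

A *trail* of length $h$ is a walk $(x_0,\dots,x_h)$ whose edges are distinct. Its *steps* are the vectors $a_i=x_i-x_{i-1}$, and its *word* is $(a_1,\dots,a_h)$. A word or a trail is *monotone* if it does not contain two opposite steps. A monotone trail is self-avoiding, and its mean step $\bar a$ satisfies $|\bar a|_1=1$. A closed trail is never monotone.

**Definition 1.** Let $\ell\ge3$. A point $x\in\mathbb Z^d$ is *$\ell$-dirty* in $\gamma$ if a non-monotone trail of $\gamma$ of length at most $\ell$ starts in $B(x,4\ell)$. Otherwise $x$ is *$\ell$-clean*.

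Given $L\geq2$, let $m$ be the smallest integer of the form $3\cdot2^j$, $j\ge1$, which is at least $(\log L)^6$.

**Definition 2.** Let $w$ be a word of length $m$ with mean step $\bar a$, and let $\bar a',\bar a''$ be the mean steps of its two halves. The word is *typical* if $|\bar a'-\bar a''|_1\le1/2$ and, for all coordinates $p,q$,
$$\Big|\frac1{m-1}\sum_{i=1}^{m-1}a_i^pa_{i+1}^q-\bar a^p\bar a^q\Big|\le\frac1{(\log L)^2}.$$
A point is *bad* in $\gamma$ if it is $m$-dirty, or if it is the start of a trail of $\gamma$ of length $m$ whose word is not typical. We denote by $b(\gamma)$ the number of bad points.

A finite cycle $\gamma$ is an edge-disjoint union of closed trails. We fix such a decomposition and list the visited vertices as $(x_i)_{i\in I}$, the indices being cyclic along each trail. Thus $I$ has $|\gamma|$ elements. For a function $\varphi$ we set
$$F_\varphi(\gamma)=\sum_{i\in I}\varphi(x_i)=\frac12\sum_v\deg_\gamma(v)\,\varphi(v),$$
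$$x_i^*=x_i+a_{i+1}-a_i,\qquad \Delta_i\varphi=\varphi(x_i^*)-\varphi(x_{i-1})-\varphi(x_{i+1})+\varphi(x_i).$$

Finally, we project a finite cycle $\gamma$ on the first two coordinates. The edges of $\mathbb Z^2$ covered an odd number of times form the boundary of a unique finite set $A(\gamma)$ of unit squares. We say that $\gamma$ *surrounds* a square $Q$ if $Q\subset A(\gamma)$ and no vertex of $\gamma$ projects into $Q$.

## 3 Results

**Deterministic initial condition.** The process starts from an arbitrary cycle $\gamma_0$ contained in $\Lambda_L$.

**Theorem 1.**

*(i) For every $\varepsilon\in(0,1/2]$ there exists $K=K(\varepsilon,d,\alpha)$ such that, for all $L\ge1$ and all $\gamma_0$,*
$$\mathbb P(\tau>KL^2)\le\exp(-L^{1-\varepsilon}).$$

*(ii) For every $\rho\ge1$ there exists $c=c(\rho,d,\alpha)>0$ such that the following holds for $L$ large. If $|\gamma_0|\le\rho L$ and $\gamma_0$ surrounds a square $z+[-2r,2r]^2$, with $z\in\mathbb Z^2$ and an integer $r\ge L/\rho$, then*
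$$\mathbb P(\tau\le cL^2)\le e^{-cL}.$$

**Random initial condition.** The plaquettes belong to $\xi_0$ independently, each with probability at most $p_0$, and $\gamma_0=\partial\xi_0$. We call such a law *sparse*.

**Theorem 2.** *There exists $p_0=p_0(d,\alpha)>0$ such that the following holds for every $\varepsilon\in(0,1/2)$, uniformly over the sparse laws.*

*(i) On $\mathbb Z^d$, for $t$ large and every $x$,*
$$\mathbb P(x\text{ is a vertex of }\gamma_s\text{ for some }s\ge t)\le\exp(-t^{1/2-\varepsilon}).$$
*In particular, almost surely each plaquette flips finitely many times.*

*(ii) On $\mathbb T_N$, for $N$ large, the errors are corrected with probability at least $1-\exp(-N^{1-\varepsilon})$, and $\mathbb P(\tau>(\log N)^{2+\varepsilon})\le1/N$.*

Part (i) extends to all dimensions the planar theorem of [10], where the exponent $1/2$ is shown to be optimal in the plane.

Theorem 2 follows from theorem 1, which follows in turn from two general estimates. The first evaluates the drift of $F_\varphi$.

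**Proposition 1.** *Let $\gamma$ be a cycle of $\Lambda_L$ and let $\varphi$ satisfy $|\nabla\varphi|\le\kappa$ on $[-L,L]^d$. Then*
$$\Big|\mathcal L_0F_\varphi(\gamma)-\alpha\sum_{i\in I}\Delta_i\varphi\Big|\le C\kappa\,m^d\,b(\gamma).$$

The second shows that bad points are rare along the evolution.

**Proposition 2.** *For $L$ large, every $n\ge1$ and every cycle $\gamma_0$ of $\Lambda_L$ with at most $n$ edges,*
$$\mathbb P\Big(\int_0^{L^3}b(\gamma_t)\,dt\ge n\sqrt L\Big)\le\exp(-nL^{1/3}).$$

**Remark.** Along a typical word, the average of $\Delta_i\varphi$ is close to $-D^2\varphi(\bar a,\bar a)$. Formally, this corresponds to a normal velocity equal to the curvature multiplied by $\alpha/|u|_1^2$, where $u$ is the unit tangent. For $d=2$ and $\alpha=1/2$ this is the coefficient of [19, 7]. The remark is not used below.

## 4 Proofs

The two propositions are proved first, then the two theorems. We begin with two elementary lemmas.

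**Lemma 1.**

*(a) Suppose that $\gamma_0$ is contained in finitely many boxes at mutual distances at least $2$. Then only plaquettes contained in these boxes can flip, and the cycles in the different boxes evolve independently.*

*(b) Any finite family of boxes can be covered by boxes at mutual distances at least $2$, without increasing their number or the sum of the quantities $1+\mathrm{diam}$.*

*(c) If $\gamma_0$ is finite, then $\tau<\infty$ almost surely.*

**Proof of lemma 1.** A plaquette cannot meet two boxes at distance at least $2$, and a plaquette with two edges in a box lies in this box. This gives (a).

Two boxes of diameters $d_1,d_2$ at distance at most $1$ lie in a box of diameter at most $d_1+d_2+1$. Merging such pairs repeatedly gives (b).

For (c), the state space is finite by (a), so it is enough to show that any nonempty cycle can be shortened. It contains a closed trail, hence a trail with word $(u,u_1,\dots,u_j,-u)$, where $j\ge1$ and each $u_i$ is orthogonal to $u$. Let $P$ be the plaquette spanned by the first two steps. If $\nu(\gamma,P)\ge3$, which is the case when $j=1$, its flip shortens $\gamma$. Otherwise its flip is neutral and exchanges $u$ and $u_1$, and we conclude by induction on $j$. $\square$

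**Lemma 2.** *Let $x$ be $\ell$-clean in $\gamma$.*

*(a) Two trails of $\gamma$ of length at most $\ell/2$, which leave a point $z\in B(x,3\ell)$ through different edges, meet only at $z$ and have no step in common.*

*(b) For each $h\le2\ell$, at most $(2d)^6$ trails of $\gamma$ of length $h$ start from $x$.*

**Proof of lemma 2.** The two trails in (a) are monotone, hence self-avoiding. Suppose that they meet again. Following the first one up to its first meeting point and returning along the second, we get a closed trail from $z$ of length at most $\ell$, which is excluded. Therefore the first trail reversed, followed by the second, is a trail of length at most $\ell$ starting in $B(x,4\ell)$. It is monotone, so no step occurs in both original trails.

For (b), let $y\in B(x,2\ell)$ and $j\le\lfloor\ell/2\rfloor$. Two distinct trails of length $j$ from $y$ separate at a point of $B(x,3\ell)$, so their last steps differ by (a). There are thus at most $2d$ such trails. A trail of length $h\le 2\ell$ from $x$ is made of at most six pieces of this kind. $\square$

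### 4.1 Evaluation of $\mathcal L_0F_\varphi$

**Proof of proposition 1.** Let $J(\gamma)$ be the number of vertices of degree at least $4$, plus the number of plaquettes with $\nu\ge3$.

Consider a neutral flip. If the two edges are opposite in the plaquette, no degree changes and $F_\varphi$ is unchanged. If they meet at a vertex $v$, then $F_\varphi$ changes by $\varphi(v^*)-\varphi(v)$, where $v^*$ is the opposite vertex of the plaquette. When $v$ has degree $2$, we have $v=x_i$ for a unique $i$, and $v^*=x_i^*$.

Conversely, let $x_i$ have degree $2$. If $a_i=a_{i+1}$, then $x_i^*=x_i$. Otherwise the two steps span a plaquette, whose flip is of the above kind unless $\nu\ge3$.

The terms which are not matched in this way number at most $CJ(\gamma)$, and each is at most $2\kappa$ in absolute value. Hence
$$\Big|\mathcal L_0F_\varphi(\gamma)-\alpha\sum_i\big(\varphi(x_i^*)-\varphi(x_i)\big)\Big|\le C\kappa J(\gamma).$$
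Along closed trails, $\sum_i(\varphi(x_{i-1})+\varphi(x_{i+1})-2\varphi(x_i))=0$. Subtracting this identity gives
$$\sum_i\big(\varphi(x_i^*)-\varphi(x_i)\big)=\sum_i\Delta_i\varphi.$$

It remains to prove that $J(\gamma)\le Cm^db(\gamma)$. Three edges of a plaquette form a non-monotone trail, so the vertices of a plaquette with $\nu\ge3$ are bad. We claim that every vertex $v$ of degree at least $4$ is within distance $m$ of a bad point.

We may assume that $v$ is $m$-clean. A trail from $v$ of length less than $m/2$ is then self-avoiding, and it can be prolonged because all degrees are even. We can thus choose three trails of length $m/2$ leaving $v$ through different edges. Let $u_1,u_2,u_3$ be their mean steps. They are monotone and have no common step by lemma 2(a), so
$$|u_2-u_3|_1=|u_2|_1+|u_3|_1=2.$$
For $j=2,3$, the first trail reversed and followed by the $j$-th is a trail of length $m$, whose halves have mean steps $-u_1$ and $u_j$. If both these words were typical, we would have $|u_2-u_3|_1\le1$. Hence the endpoint of the first trail is bad, and the claim is proved. $\square$

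### 4.2 Evaluation of $\int b(\gamma_t)\,dt$

Let $\Omega$ be the set of the cycles of $\Lambda_L$ with at most $n$ edges. For $g:\Omega\to\mathbb R$, we set $\|g\|^2=\sum_\gamma g(\gamma)^2$ and
$$\mathcal D(g)=\sum_{\gamma,P:\ \nu(\gamma,P)=2}\big(g(\gamma)-g(\gamma^P)\big)^2+\sum_{\gamma,P:\ \nu(\gamma,P)\ge3}g(\gamma)^2,$$
$$D_\ell(g)=\sum_\gamma g(\gamma)^2\,\mathrm{card}\{x:x\text{ is }\ell\text{-dirty in }\gamma\}.$$
Our aim is to bound $\sum_\gamma b(\gamma)g(\gamma)^2$ by $\mathcal D(g)$. To do so, we shuffle the steps of one trail while keeping the rest of the cycle fixed.

**Notation.** Fix $\ell\ge3$ and $2\le h\le2\ell$. Given a point $x$, a set of edges $\chi$ and a word $w$ of length $h$, let $\omega$ be the walk from $x$ with word $w$. The triple $(x,\chi,w)$ is *admissible* if

- $\omega$ is a trail which uses no edge of $\chi$;
- $\gamma=\chi\cup\omega$ belongs to $\Omega$;
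- $x$ is $\ell$-clean in $\gamma$.

Admissible triples are in bijection with the triples $(x,\gamma,\omega)$ where $\gamma\in\Omega$, $x$ is $\ell$-clean in $\gamma$, and $\omega$ is a trail of $\gamma$ of length $h$ from $x$.

A *fibre* is a triple $(x,\chi,W)$, where $W$ is the set of all the rearrangements of some word of length $h$. For $w\in W$, we put $G(w)=g(\chi\cup\omega)$ if $(x,\chi,w)$ is admissible, and $G(w)=0$ otherwise. We denote by $\bar G$ the mean of $G$ over $W$, and we set
$$V=\sum_{w\in W}(G(w)-\bar G)^2.$$

**Lemma 3.** *For fixed $\ell$ and $h$, we have $\ \sum_{\text{fibres}}V\le C\ell^{d+4}\big(\mathcal D(g)+D_\ell(g)\big)$.*

**Proof of lemma 3.** Let $w^i$ be the word $w$ with the steps $i$ and $i+1$ exchanged. Any permutation of $h$ letters is a product of at most $h^2$ such exchanges, and each of them is a bijection of $W$. Using the triangle inequality in $\ell^2(W)$ and averaging over the permutations, we get
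$$V\le h^4\sum_i\sum_{w\in W}\big(G(w)-G(w^i)\big)^2\le2h^4\sum_i\ \sum_{w\text{ admissible}}\big(G(w)-G(w^i)\big)^2.$$

Let $(x,\chi,w)$ be admissible, with cycle $\gamma$, and suppose that $w^i\ne w$. The steps $i$ and $i+1$ span a plaquette $P\subset B(x,2\ell)$. Since $x$ is $\ell$-clean, we have $\nu(\gamma,P)=2$. The walk with word $w^i$ is therefore a trail which avoids $\chi$, and together with $\chi$ it forms $\gamma^P\in\Omega$. Thus $G(w^i)=g(\gamma^P)$ unless $x$ is $\ell$-dirty in $\gamma^P$, and
$$\big(G(w)-G(w^i)\big)^2\le2\big(g(\gamma)-g(\gamma^P)\big)^2+2g(\gamma^P)^2\,\mathbf 1_{\{x\text{ is }\ell\text{-dirty in }\gamma^P\}}.$$

By lemma 2(b), a given triple $(x,\gamma,P)$ arises from at most $(2d)^6$ choices of $(\chi,w,i)$. We now sum over $(x,\gamma,P)$. In the first term, there are at most $C\ell^d$ points $x$ for each $P$. In the second, we change variables from $\gamma$ to $\gamma^P$, and there are at most $C\ell^d$ plaquettes $P$ for each $x$. This gives the result. $\square$

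**Lemma 4.** *Let $\Gamma=\exp(C(\log\log L)^2)$, with $C$ large enough. For $L$ large and every $g$,*
$$\sum_\gamma b(\gamma)g(\gamma)^2\le\Gamma\,\mathcal D(g)+nL^{-4}\|g\|^2.$$

**Proof of lemma 4.** We first bound $D_m$, by induction on the scale. A non-monotone trail of length at most $3$ consists of three edges of a plaquette, so $D_3\le C\mathcal D$.

Consider a fibre whose words are not monotone. Two given letters are adjacent in a uniform rearrangement with probability $2/h\ge1/\ell$. Hence at least a fraction $1/\ell$ of the words of $W$ contain two consecutive opposite steps. These words are not admissible, so $G$ vanishes on them. It follows that $|W|\bar G^2\le\ell V$, and therefore
$$\sum_{w\in W}G(w)^2=V+|W|\bar G^2\le(\ell+1)V.$$
We sum over these fibres and over $h\le2\ell$. Lemma 3 yields
$$\sum_\gamma g(\gamma)^2\,\mathrm{card}\left\{y:\begin{array}{l}y\text{ is }\ell\text{-clean and starts a non-monotone}\\ \text{trail of length at most }2\ell\end{array}\right\}\le C\ell^{d+6}(\mathcal D+D_\ell).$$
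Every $2\ell$-dirty point is within distance $8\ell$ of such a point $y$ or of an $\ell$-dirty point. Thus
$$\mathcal D+D_{2\ell}\le C\ell^{2d+6}(\mathcal D+D_\ell).$$
Iterating from $\ell=3$, we obtain
$$D_m\le\exp\big(C(\log m)^2\big)\,\mathcal D.\tag{1}$$

We next take $\ell=h=m$ and deal with the words which are not typical. Let $w$ be uniform in a class $W$, so that $\bar a$ is fixed. The vector $\bar a'-\bar a''$ has mean zero, and
$$\mathbb E\,a_i^pa_{i+1}^q=\frac{m^2\bar a^p\bar a^q-\sum_ja_j^pa_j^q}{m(m-1)}=\bar a^p\bar a^q+O(1/m).$$
Each of the averages in definition 2 changes by $O(1/m)$ when two letters are exchanged. We reveal the letters one by one and apply Azuma's inequality. It shows that $w$ fails to be typical with probability at most
$$C\exp\big(-cm/(\log L)^4\big)\le L^{-5}.$$
Consequently, in each fibre,
$$\sum_{w\text{ not typical}}G(w)^2\le2V+2L^{-5}|W|\bar G^2\le2V+2L^{-5}\sum_{w\in W}G(w)^2.$$
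A cycle of $\Omega$ has at most $n$ vertices. By lemma 2(b), the sum of $\sum_wG(w)^2$ over all the fibres is thus at most $(2d)^6n\|g\|^2$. Together with lemma 3, this gives
$$\sum_\gamma b(\gamma)g(\gamma)^2\le D_m+Cm^{d+4}(\mathcal D+D_m)+2(2d)^6nL^{-5}\|g\|^2.$$
We conclude with (1), since $\log m\le C\log\log L$. $\square$

**Proof of proposition 2.** The process stays in $\Omega$. We set $\theta=\alpha/(2\Gamma)$, $M=L^{d+2}$ and
$$u_t(\gamma)=\mathbb E\Big[\exp\Big(\theta\int_0^tb(\gamma_s)\,ds\Big);\ \gamma_t=\gamma\Big],\qquad g_t(\gamma)=M^{|\gamma|/2}u_t(\gamma).$$
The forward equation for $u_t$ gives
$$\frac d{dt}\|g_t\|^2=2\theta\sum_\gamma b(\gamma)g_t(\gamma)^2+2\sum_{\gamma,P}c(\gamma,P)\,g_t(\gamma)\Big(M^{(|\gamma^P|-|\gamma|)/2}g_t(\gamma^P)-g_t(\gamma)\Big).$$
By symmetry, the neutral flips contribute $-\alpha\sum_{\nu=2}(g_t(\gamma)-g_t(\gamma^P))^2$. A flip with $\nu\ge3$ contributes at most
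$$2M^{-1}g_t(\gamma)g_t(\gamma^P)-2g_t(\gamma)^2\le-g_t(\gamma)^2+M^{-2}g_t(\gamma^P)^2.$$
Since $\Lambda_L$ has at most $CL^d$ plaquettes, the terms $M^{-2}g_t(\gamma^P)^2$ add up to at most $L^{-4}\|g_t\|^2$. With lemma 4, we get
$$\frac d{dt}\|g_t\|^2\le(2\theta\Gamma-\alpha)\mathcal D(g_t)+(2\theta n+1)L^{-4}\|g_t\|^2\le2nL^{-4}\|g_t\|^2.$$
Hence $\|g_{L^3}\|^2\le M^ne^{2n/L}$. Moreover $\sum_{\gamma\in\Omega}M^{-|\gamma|}\le(1+1/M)^{CL^d}\le e$. The Cauchy–Schwarz inequality now yields
$$\mathbb E\exp\Big(\theta\int_0^{L^3}b(\gamma_t)\,dt\Big)=\sum_\gamma M^{-|\gamma|/2}g_{L^3}(\gamma)\le\exp(Cn\log L).$$
Since $\theta=L^{-o(1)}$, Markov's inequality completes the proof. $\square$

### 4.3 Proof of theorem 1: the upper bound

The following lemma serves for both parts of the theorem.

**Lemma 5.** *Let $\gamma_0$ be a cycle of $\Lambda_L$ with at most $n$ edges. Let $\varphi_t(x)\ge0$ be smooth on $[0,T]\times[-L,L]^d$, with $|\nabla\varphi_t|\le\kappa$. Then, for $t\le T$,*
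$$F_{\varphi_t}(\gamma_t)\le F_{\varphi_0}(\gamma_0)+\int_0^t\big(F_{\partial_s\varphi_s}+\mathcal L_0F_{\varphi_s}\big)(\gamma_s)\,ds+Z_t,$$
*where $Z$ is a martingale which satisfies, for $0<y\le4dn\kappa T$,*
$$\mathbb P\Big(\sup_{t\le T}Z_t\ge y\Big)\le\exp\Big(-\frac{y^2}{16\,dn\kappa^2T}\Big).$$

**Proof of lemma 5.** A flip with $\nu\ge3$ increases no degree, so it does not increase $F_{\varphi_t}$. We discard these jumps, and we let $Z$ be the compensated sum of the jumps due to the neutral flips.

These jumps have size at most $2\kappa$ and total rate at most $dn$. Since $e^u-1-u\le u^2$ for $|u|\le1$, the process $\exp(\vartheta Z_t-4dn\kappa^2\vartheta^2t)$ is a supermartingale when $0\le2\kappa\vartheta\le1$. We apply the maximal inequality with $\vartheta=y/(8dn\kappa^2T)$. $\square$

We now show that a time of order $L^2$ suffices to divide the length by a power of $L$.

**Lemma 6.** *Let $0<\eta\le1/8$ and $T=2d^2L^2/\alpha$. For $L$ large (depending on $\eta$), every $n\ge L^{1-\eta}$ and every cycle $\gamma_0$ of $\Lambda_L$ with at most $n$ edges,*
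$$\mathbb P\big(|\gamma_T|>nL^{-\eta/2}\big)\le\exp(-L^{1-6\eta}).$$

**Proof of lemma 6.** Let $\lambda=\eta(\log L)/d$ and
$$\varphi_t(x)=\exp\Big(\lambda\Big(\frac{|x|^2}{L^2}-d+\frac{\alpha(t-T)}{dL^2}\Big)\Big).$$
On $[-L,L]^d$ and for $t\le T$, we have
$$\varphi_t\le1,\qquad\varphi_0\le L^{-2\eta},\qquad\varphi_T\ge L^{-\eta},\qquad\partial_t\varphi_t=\frac{\alpha\lambda}{dL^2}\varphi_t,$$
$$|D^k\varphi_t|\le C(\lambda/L)^k\varphi_t\quad(k\le3),\qquad D^2\varphi_t(u,u)\ge\frac{2\lambda}{L^2}|u|^2\varphi_t.$$
In particular, $\varphi_t$ varies by a factor at most $2$ over a distance $2m$.

We fix $t$, write $\varphi=\varphi_t$, and let $\gamma$ be a cycle of $\Lambda_L$. We have
$$\Delta_i\varphi=-\int_0^1\!\!\int_0^1D^2\varphi(x_i-sa_i+s'a_{i+1})(a_i,a_{i+1})\,ds\,ds'.\tag{2}$$
We average over windows along each closed trail:
$$\sum_{i\in I}\Delta_i\varphi=\sum_{j\in I}S_j,\qquad S_j=\frac1{m-1}\sum_{i=j+1}^{j+m-1}\Delta_i\varphi.$$

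Suppose that $x_j$ is not bad. Its closed trail then has length larger than $m$, and $(x_j,\dots,x_{j+m})$ is a monotone trail with a typical word. Its mean step satisfies $|\bar a|^2\ge1/d$. By (2) and definition 2, for $L$ large,
$$S_j\le-D^2\varphi(x_j)(\bar a,\bar a)+C\varphi(x_j)\Big(\frac{\lambda^2}{L^2(\log L)^2}+\frac{m\lambda^3}{L^3}\Big)\le-\frac\lambda{dL^2}\,\varphi(x_j).$$
Hence $\partial_t\varphi(x_j)+\alpha S_j\le0$. There are at most $d\,b(\gamma)$ other indices $j$, and for each of them this quantity is at most $C\lambda^2/L^2$. Proposition 1, with $\kappa=C\lambda/L$, now gives
$$\big(F_{\partial_t\varphi_t}+\mathcal L_0F_{\varphi_t}\big)(\gamma)\le\frac{Cm^d\lambda}L\,b(\gamma).$$

By proposition 2, the time integral of the right side along the process is at most $Cm^d\lambda nL^{-1/2}\le nL^{-2\eta}$, except with probability $\exp(-nL^{1/3})$. By lemma 5, we have $Z_T\le nL^{-2\eta}$, except with probability $\exp(-cnL^{-4\eta}/\lambda^2)$. Outside these two events,
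$$L^{-\eta}|\gamma_T|\le F_{\varphi_T}(\gamma_T)\le3nL^{-2\eta}.$$
For $L$ large, $3L^{-\eta}\le L^{-\eta/2}$ and the two probabilities add up to at most $\exp(-L^{1-6\eta})$. $\square$

**End of the proof of theorem 1(i).** Let $\eta=\varepsilon/7$ and $j_0=\lceil2(d+1)/\eta\rceil$. For $L$ large we have $|\gamma_0|\le L^{d+1}$, and the length never increases. Applying lemma 6 at most $j_0$ times, we get
$$\mathbb P\big(|\gamma_{j_0T}|>L^{1-\eta}\big)\le j_0\exp(-L^{1-6\eta})\le\tfrac12\exp(-L^{1-\varepsilon}).\tag{3}$$

We finish by induction on $L$. Choose first $L_*$ large, depending only on $\varepsilon,d,\alpha$. By lemma 1(c), we can then choose $K\ge4j_0d^2/\alpha$ such that the statement holds for all $L\le L_*$.

Let $L>L_*$ and $\ell=\lceil L^{1-\eta}\rceil<L$. Outside the event in (3), the cycle has at most $\ell$ edges at time $KL^2/2$. By lemma 1(b), it is then covered by at most $\ell$ boxes at mutual distances at least $2$, each contained in a translate of $\Lambda_\ell$. We use lemma 1(a), and we apply the induction hypothesis on $\lfloor L^2/(2\ell^2)\rfloor$ successive time intervals of length $K\ell^2$. The probability that one of these cycles survives for a further time $KL^2/2$ is at most
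$$\ell\exp\Big(-\ell^{1-\varepsilon}\Big\lfloor\frac{L^2}{2\ell^2}\Big\rfloor\Big)\le L\exp(-cL^{1-\varepsilon+\eta})\le\tfrac12\exp(-L^{1-\varepsilon}).$$
These last inequalities do not involve $K$, so the choice of $L_*$ is legitimate. $\square$

### 4.4 Proof of theorem 1: the lower bound

Let $\psi:\mathbb R^2\to[0,1]$ be smooth, equal to $1$ on $[-1,1]^2$ and to $0$ outside $[-2,2]^2$. For $x\in\mathbb R^d$ with first two coordinates $x^1,x^2$, we set
$$\varphi(x)=\psi\big(((x^1,x^2)-z)/r\big).$$
Then $F_\varphi(\gamma_0)=0$. By proposition 1 and (2),
$$\mathcal L_0F_\varphi(\gamma)\le C\frac{|\gamma|}{r^2}+C\frac{m^d}r\,b(\gamma).$$
We take $n=\rho L$ and $T=c_1L^2$. By proposition 2, except with probability $\exp(-L^{4/3})$,
$$\sup_{t\le T}\int_0^t\mathcal L_0F_\varphi(\gamma_s)\,ds\le C\rho^3c_1L+C\rho^2m^d\sqrt L\le r/2,$$
provided that $c_1=c_1(\rho)$ is small and $L$ is large. We apply lemma 5 with $\kappa=C/r$ and $y=r/2$. It shows that, with probability at least $1-e^{-c_2L}$ for some $c_2=c_2(\rho)>0$,
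$$F_\varphi(\gamma_t)<r\quad\text{for all }t\le T.\tag{4}$$

The square $Q'=z+[-r,r]^2$ has $2r$ rows and $2r$ columns of unit squares. Call a row or a column *mixed* if it contains squares both inside and outside $A(\gamma_t)$. Each mixed row or column accounts for a different edge of $\gamma_t$ on whose endpoints $\varphi=1$. Under (4), fewer than $r$ rows and fewer than $r$ columns are mixed.

Every unmixed row crosses every unmixed column, so their squares are either all inside or all outside $A(\gamma_t)$. The number of squares of $Q'$ in $A(\gamma_t)$ is therefore less than $r^2$ or more than $3r^2$. This number is $4r^2$ at time $0$, and a flip changes it by at most one. It thus stays above $3r^2$ until time $T$, whence $\tau>T$. $\square$

### 4.5 Proof of theorem 2

A *chain* is a sequence of rings at increasing times, in which consecutive rings belong to plaquettes having a common edge. Let $E(x,R,t)$ be the event that the plaquettes of $B(x,R)$ carry no chain of $\lceil R/4\rceil$ rings before time $t$.

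**Lemma 7.** *Let $R$ be a large integer with $R\ge240\,dt$. Then $E(x,R,t)$ has probability at least $1-e^{-R/5}$. On this event, the process started from $\xi_0$ and the process started from the part of $\xi_0$ in $B(x,R)$ perform the same flips in $B(x,R/2)$ until time $t$.*

**Proof of lemma 7.** With $j=\lceil R/4\rceil$, the expected number of such chains is at most $CR^d(8dt)^j/j!\le CR^de^{-j}$.

The two initial cycles agree in $B(x,R-1)$. If a plaquette of this ball flips in only one of the processes, then the same has happened earlier to a plaquette sharing an edge with it. Starting from a plaquette of $B(x,R/2)$ and going back in time, we obtain a chain of $j$ rings in $B(x,R)$. $\square$

**The cleaned process.** Let $L_0$ be a large integer, and set
$$L_k=L_0^{6^k},\qquad T_k=L_k^{5/6},\qquad r_k=L_k^{1/2}.$$
We regard two plaquettes as connected if they share a vertex. The process $\zeta_t$ starts from $\xi_0$ and performs the same flips as $\xi_t$. In addition, at each time $T_k$ with $k\ge1$, we erase every component of $\zeta$ which has empty boundary and diameter at most $r_k$. Thus $\partial\zeta_t=\gamma_t$ at all times.

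We say that $x$ is *$k$-good* if $E(x,L_k,T_k)$ occurs and if the cleaned process started from the part of $\xi_0$ in $B(x,L_k)$ is empty at time $T_k$. By lemma 1(a), this event depends only on the errors and the clocks in $B(x,L_k)$.

The erasure of a plaquette at time $T_i$ depends only on the plaquettes within distance $r_i+2$ of it, and $\sum_{i\le k}(r_i+3)<L_k/2-1$. Lemma 7 therefore implies that
$$\text{no plaquette of }\zeta_{T_k}\text{ contains a }k\text{-good point.}\tag{5}$$
Let $q_k$ be the supremum, over $x$ and over the sparse laws, of the probability that $x$ is not $k$-good.

**Lemma 8.** *Let $\xi_0$ have a sparse law supported in a ball of radius $R$ of $\mathbb Z^d$. Let $n\ge1$ be an integer and $\ell=7nL_k$. With probability at least $1-((2R+1)^dq_k)^n$, the set $\zeta_{T_k}$ is covered by at most $n$ boxes of diameter at most $\ell$, at mutual distances at least $2$. The same holds for a sparse law on $\mathbb T_N$, with $R=N$, if $\ell<N/4$.*

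**Proof of lemma 8.** The plaquettes of $\zeta_{T_k}$ lie in the ball, or in the torus. Points at mutual distances larger than $2L_k$ are $k$-good independently. The probability that there are $n$ such points, none of them $k$-good, is thus at most $((2R+1)^dq_k)^n$.

Otherwise, by (5), fewer than $n$ balls of radius $2L_k+1$ cover $\zeta_{T_k}$. We merge them as in lemma 1(b). On the torus, the condition $\ell<N/4$ prevents the boxes from wrapping around. $\square$

On the event of lemma 8, all the later flips take place inside these boxes. By the Markov property and theorem 1(i), for any $\delta\in(0,1/2]$, the cycle is then empty at time $T_k+K(\delta)\ell^2$, except with conditional probability
$$n\exp(-\ell^{1-\delta}).\tag{6}$$

**Evaluation of $q_k$.** We claim that, for suitable $L_0$ and $p_0$,
$$q_k\le\exp(-L_k^{1/7})\quad\text{for all }k\ge0.\tag{7}$$
For $k=0$ we have $q_0\le CL_0^dp_0+e^{-L_0/5}$, so (7) holds once $p_0$ is small in terms of $L_0$.

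Assume (7) at rank $k$. The part of $\xi_0$ in $B(x,L_{k+1})$ has a sparse law. We apply lemma 8 and (6) to it, with $R=L_{k+1}$, $n=L_k$ and $\delta=1/2$. For $L_0$ large, $\ell=7L_k^2$ satisfies
$$T_k+K\ell^2\le T_{k+1},\qquad\ell\le r_{k+1}.$$
Outside the exceptional events, all the components present at time $T_{k+1}$ have empty boundary and diameter at most $r_{k+1}$, so they are erased. Hence, for $L_0$ large,
$$q_{k+1}\le\big((2L_k^6+1)^dq_k\big)^{L_k}+L_ke^{-2L_k}+e^{-L_{k+1}/5}\le3e^{-L_k}\le\exp(-L_{k+1}^{1/7}).$$
This proves (7). Notice that $L_0$ and $p_0$ do not depend on $\varepsilon$.

**End of the proof on $\mathbb Z^d$.** Let $0<\delta<1/8$ and let $t$ be large. We choose $k$ such that $L_k\le t^\delta<L_{k+1}$, so that $q_k\le\exp(-t^{\delta/42})$. We set
$$R=\lceil t^2\rceil,\qquad n=\lfloor t^{1/2-2\delta}\rfloor.$$
Then $(2R+1)^dq_k\le1/e$ and $T_k+K(\delta)\ell^2\le t$. By lemma 8 and (6), the process started from the part of $\xi_0$ in $B(x,R)$ has an empty cycle at time $t$, except with probability
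$$e^{-n}+n\exp(-n^{1-\delta})\le\exp(-t^{1/2-3\delta}).$$
Comparing it with the true process until time $2t$ by lemma 7, we get
$$\mathbb P\big(x\text{ is a vertex of }\gamma_s\text{ for some }s\in[t,2t]\big)\le2\exp(-t^{1/2-3\delta}).\tag{8}$$
We take $\delta=\varepsilon/4$ and sum over the intervals $[2^jt,2^{j+1}t]$. This proves (i).

**End of the proof on the torus.** For $t=(\log N)^{2+\varepsilon}$, the ball $B(x,R+1)$ embeds in $\mathbb T_N$, so (8) still holds. We choose $\delta$ such that $(2+\varepsilon)(1/2-3\delta)>1$. A union bound over $x$ then gives $\mathbb P(\tau>t)\le1/N$ for $N$ large.

It remains to prove that the errors are corrected. Let $\delta=\varepsilon/3$, choose $k$ such that $L_k\le N^\delta<L_{k+1}$, and perform the erasures only up to time $T_k$. We apply lemma 8 with $n=\lfloor N^{1-2\delta}\rfloor$. With probability at least $1-e^{-n}\ge1-\exp(-N^{1-\varepsilon})$, the set $\zeta_{T_k}$ is covered by boxes of diameter less than $N/4$, at mutual distances at least $2$. On this event, $\tau<\infty$ almost surely, by lemma 1(a) and (c).

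The set $\xi_\tau$ is then the sum modulo $2$ of the erased components and of the final contents of these boxes. Each of these sets of plaquettes has empty boundary and lies in a box. A box is contractible, so each of them is the boundary of a set of three-dimensional cells. The same is therefore true of $\xi_\tau$. $\square$
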